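\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{ntn}{Notation}
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[A scalar gradient for $p$-energies]{A scalar gradient for $p$-energies on the Menger sponge and higher-dimensional Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
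We prove that, for every $p\in(1,\infty)$, the self-similar $p$-energy on the Menger sponge has index one. The same holds for every generalized Sierpi\'nski carpet of base three in every dimension, and more generally for every monotone carpet of odd base. Thus there are a measure $\nu$ and a linear, real-valued gradient $\partial$ such that the energy measure of $f$ is $|\partial f|^p\nu$, although the carpet may have arbitrarily large topological dimension. It follows that any Sobolev function is almost everywhere differentiable with respect to any other one, and that a quasisymmetric map changes the critical energy only by a scalar weight.
\end{abstract}

\maketitle

\section{Introduction}

On $\R^D$ the gradient comes first and the $p$-energy $\int|\nabla f|^p\,dx$ is defined from it. On a generalized Sierpi\'nski carpet $K$ the energy $(\E_p,\F_p)$ is obtained as a scaling limit, and no gradient is given. The construction is due to Barlow and Bass \cite{BB99} and Kusuoka and Zhou \cite{KZ92} for $p=2$, and to Shimizu \cite{Shi24} and Kigami \cite{Kig23} for $p$ above the Ahlfors regular conformal dimension $\dim_{\rm ARC}K$. It was extended to all $p>1$ by Murugan and Shimizu \cite{MS25} on the planar carpet and by Murugan \cite{Mur26} in general. In \cite{Shi24} each $f\in\F_p$ is also given an energy measure $\Gamma(f)$, a substitute for $|\nabla f|^p\,dx$. The aim of this paper is to identify the gradient behind these measures.

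The basic question is how many components this gradient has. For $f_1,\dots,f_d\in\F_p$ and a measure $\lambda$ dominating their energy measures, the function
\begin{equation}\label{eq:N}
N_x(\xi)=\Bigl(\frac{d\Gamma(\xi_1f_1+\dots+\xi_df_d)}{d\lambda}(x)\Bigr)^{1/p},\qquad \xi\in\R^d,
\end{equation}
is a seminorm for $\lambda$-a.e.\ $x$. The \emph{index} is the largest $d$ for which it can be a norm on a set of positive measure \cite{Hin10,EM25}. It equals $D$ on $\R^D$, and it is the counterpart of the dimension of Cheeger's differentiable structure \cite{Che99}. For $p=2$ it is the martingale dimension of the associated diffusion \cite{Hin10}.

For $p=2$, Kusuoka \cite{Kus89} proved that Sierpi\'nski gaskets have index one, and Hino \cite{Hin08} extended this to nested fractals. On generalized Sierpi\'nski carpets Hino \cite{Hin13} bounded the index by the spectral dimension; see \cite{EM25,CM26} for bounds in general settings. This determines the index only when the spectral dimension is less than two. Eriksson-Bique and Murugan \cite{EM26} ask whether some carpet has martingale dimension greater than one. For general $p$, Yang \cite{Yan26} proved index one on the standard planar carpet, as the main step in his uniqueness theorem. His proof requires $\beta_p/p>\alpha/2$, where $\alpha$ is the Hausdorff dimension and $\beta_p$ is the $p$-walk dimension. At $p=\dim_{\rm ARC}K$ this says $\dim_{\rm ARC}K<2$. The Menger sponge has spectral dimension and conformal dimension greater than two, so it already lies outside both criteria.

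We prove that the index is one for every $p\in(1,\infty)$, with no restriction on any dimension, on all \emph{monotone} carpets of odd base (Theorem \ref{thm:index}). This class contains every generalized Sierpi\'nski carpet of base three. In particular it contains the Menger sponge, all the cubical Menger compacta, and the carpet in $\R^D$ obtained by removing central cubes. The last of these contains cubes of dimension $D-1$, and yet its gradient has a single component.

We now describe the proof. If the index is at least two, a blow-up in the manner of Cheeger and Hino gives a circle of $p$-harmonic functions $h_\xi$ that all have the same energy measure $\nu\ne0$. We examine them near a hyperplane $\Pi$ through the centers of a layer of cells. Let $a$ be the base, let $\rho_p$ be the scaling factor of $\E_p$, and let $M$ be the number of cubes in the middle layer of the pattern. There are three ingredients.
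\begin{enumerate}
\item The flux of a harmonic function through $\Pi$ is a locally finite signed measure. This follows from the reflection in $\Pi$ and a nonlinear form of Kato's inequality \cite{Kat72}. The flux of $h_\xi$ is odd in $\xi$, so near a typical point of $\Pi$ it almost vanishes for some $\xi$.
\item If the flux vanishes, the energy within distance $a^{-k}$ of $\Pi$ is $O(a^{-k})$. This is proved by folding outer layers onto inner ones.
\item The strict inequality $\rho_pMa^{1-p}<1$ holds. For the full cube it would be an equality.
\end{enumerate}
Together they show that $\nu$ is so thin along $\Pi$ that a test function can be cut off there at no cost. A cube bounded by such hyperplanes is then insulated, so it carries no energy, and this is a contradiction.

The method needs hyperplanes that are mirrors and bottlenecks at the same time. It does not cover carpets of even base or non-monotone patterns. Nor do we decide whether the Menger sponge attains its conformal dimension, a question recently answered in the negative for the planar carpet (see \cite{WWZ26} and the references there). Remark \ref{rmk:att} records what our theorem says about it.

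\medskip
\noindent\textbf{Outline.}
Section \ref{sec:pre} gives the setting and the main results. Section \ref{sec:calc} develops the calculus of energy measures that we need, and Section \ref{sec:blow} contains the blow-up. Ingredients (1) and (2) are proved in Section \ref{sec:flux}, and (3) in Section \ref{sec:strict}. The proofs are completed in Section \ref{sec:proof}.

\begin{ntn}
We fix $p\in(1,\infty)$ and put $p'=p/(p-1)$. Distances in $\R^D$ are taken in the maximum norm, and $x=(x',x_D)$. We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on the carpet and the energy unless stated otherwise. Identities between elements of $L^p$ hold almost everywhere.
\end{ntn}

\section{Preliminary and results}\label{sec:pre}

\subsection{Monotone Sierpi\'nski carpets}
Let $D\ge2$, let $a=2b+1\ge3$ be odd, and put $J=\{-b,\dots,b\}$ and $Q=[-1,1]^D$. For $S\subsetneq J^D$ and $i\in S$ define $F_i(x)=(x+2i)/a$ on $\R^D$, and let $K$ be the attractor of these maps. We assume that $K$ is a generalized Sierpi\'nski carpet: the set $\bigcup_{i\in S}F_i(Q)$ is invariant under the symmetries of $Q$, is connected, satisfies the non-diagonality condition, and contains the edges of $Q$. See \cite[Definition 2.1]{Shi24}.

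For $w\in W_n=S^n$ put $|w|=n$, $F_w=F_{w_1}\circ\dots\circ F_{w_n}$, $K_w=F_w(K)$ and $Q_w=F_w(Q)$. The cube $Q_w$ has side $2a^{-n}$ and center in $2a^{-n}\Z^D$. By symmetry, and since $K$ contains the vertices of $Q$, two cells $K_v,K_w$ meet if and only if $Q_v,Q_w$ do. We then write $v\sim w$. Two words of the same length are \emph{face-adjacent} if their cubes meet in a $(D-1)$-dimensional face. Non-diagonality gives the following property at every level \cite{Kaj10}.
\begin{itemize}
\item[(ND)] If $v,w\in W_n$ and $v\sim w$, they are joined by a chain of face-adjacent words of $W_n$ whose cubes all contain $Q_v\cap Q_w$.
\end{itemize}
Let $\mu$ be the uniform self-similar probability measure on $K$, and let $f_w$ be the $\mu$-mean of $f$ on $K_w$. We write $\Sigma=S^{\mathbb N}$, $\Sigma_w$ for a cylinder, and $\pi\colon\Sigma\to K$ for the coding map.

\begin{dfn}
The carpet is \emph{monotone} if $(i',s)\in S$ implies $(i',s')\in S$ for all $s'\in J$ with $|s'|\ge|s|$. We put $T=\{i'\in J^{D-1}\mid(i',0)\in S\}$ and $M=\#T$.
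\end{dfn}

Every carpet of base three is monotone. Indeed, by symmetry, membership of $i$ in $S$ depends only on the number of zero coordinates of $i$. This number changes by one between face-adjacent digits, and $S$ is face-connected and contains the corners. So $S$ consists of the digits with at most $k$ zero coordinates, for some $1\le k\le D-1$. The Menger sponge is the case $D=3$, $k=1$.

\subsection{Self-similar $p$-energies}
Let $\F\subseteq L^p(K,\mu)$ be a subspace containing the constants, and let $\E^{1/p}$ be a seminorm on $\F$ that vanishes on constants. Put $\CC=\F\cap C(K)$. We call $(\E,\F)$ a \emph{self-similar $p$-energy} with scaling factor $\rho$ if the following hold.
\begin{itemize}
\item[(E1)] With the norm $(\|f\|_{L^p}^p+\E(f))^{1/p}$, the space $\F$ is a separable reflexive Banach space. The set $\CC$ is dense in $\F$ and in $C(K)$.
\item[(E2)] If $f\in\F$ and $\Phi\colon\R\to\R$ is Lipschitz, then $\Phi\circ f\in\F$ and $\E(\Phi\circ f)\lesssim{\rm Lip}(\Phi)^p\E(f)$.
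\item[(E3)] $\F$ and $\E$ are invariant under the symmetries of $Q$.
\item[(E4)] For $f\in\F$ we have $f\circ F_i\in\F$ and $\E(f)=\rho\sum_{i\in S}\E(f\circ F_i)$. If $f\in C(K)$ and $f\circ F_i\in\F$ for all $i$, then $f\in\F$.
\item[(E5)] $\rho\,\#S>1$, and $\|f-\int f\,d\mu\|_{L^p}^p\lesssim\E(f)$ for $f\in\F$.
\end{itemize}
Such an energy exists on every generalized Sierpi\'nski carpet for every $p$. See \cite{Shi24} for $p>\dim_{\rm ARC}K$, \cite[Theorem 1.1]{MS25} for the planar carpet, and \cite[Section 4 and (2.16)]{Mur26} in general. For these energies $\rho=1$ at $p=\dim_{\rm ARC}K$. We use nothing about the energy beyond (E1)--(E5). Note that $\CC$ is a lattice and an algebra by (E2).

As in \cite[Section 7]{Shi24}, let $\m_f$ be the measure on $\Sigma$ with $\m_f(\Sigma_w)=\rho^{|w|}\E(f\circ F_w)$, and put $\Gamma(f)=\pi_*\m_f$. We regard $\Gamma(f)$ as a measure on $\R^D$. Approximating $\pi^{-1}(B)$ by finite unions of cylinders shows that $\Gamma(\cdot)(B)^{1/p}$ is a seminorm for every Borel set $B$. The seminorms $N_x$ in \eqref{eq:N} are defined first for rational $\xi$ and then by continuity.

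\subsection{Main results}
In the following statements, and in the rest of the paper, $K$ is a monotone carpet of odd base and $(\E,\F)$ is a self-similar $p$-energy on $K$.

\begin{thm}\label{thm:index}
$(\E,\F)$ has index one. That is, for any $f_1,f_2\in\F$ and $\lambda=\Gamma(f_1)+\Gamma(f_2)$, the seminorm $N_x$ on $\R^2$ has a non-trivial kernel for $\lambda$-a.e.\ $x$.
\end{thm}

Energy measures do not charge the boundaries of the cubes $Q_w$ (Lemma \ref{lem:null}). For $x\in K$ outside these boundaries, let $[x]_n$ be the word of $W_n$ whose cell contains $x$.

\begin{thm}\label{thm:grad}
There are a finite Borel measure $\nu$ on $K$ and a linear map $\partial\colon\F\to L^p(K,\nu;\R)$ with the following properties.
\begin{enumerate}
\item $\Gamma(f)=|\partial f|^p\nu$, and so $\E(f)=\int_K|\partial f|^p\,d\nu$, for all $f\in\F$.
\item $\partial(\Phi\circ f)=\Phi'(f)\,\partial f$ and $\partial(fg)=f\,\partial g+g\,\partial f$ for $f,g\in\CC$ and $\Phi\in C^1(\R)$.
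\item For $f,g\in\F$ and $\Gamma(g)$-a.e.\ $x$, the number $c=\partial f(x)/\partial g(x)$ satisfies
\[
\lim_{n\to\infty}\frac{\E\bigl((f-cg)\circ F_{[x]_n}\bigr)}{\E(g\circ F_{[x]_n})}=0 .
\]
\end{enumerate}
\end{thm}

A quasiconformal map of $\R^D$ may distort the $D$-energy differently in different directions. On our carpets this cannot happen.

\begin{thm}\label{thm:qs}
Suppose that $\rho=1$, and let $\Psi\colon K\to K$ be a quasisymmetric homeomorphism. There is a Borel function $\omega_\Psi$, bounded away from $0$ and $\infty$, such that $f\circ\Psi\in\CC$ and
\[
\Psi_*\Gamma(f\circ\Psi)=\omega_\Psi\,\Gamma(f)\qquad\text{for all }f\in\CC .
\]
\end{thm}

The holes of $K$ enter the proof only through the next inequality. At $\rho=1$ it says that Tyson's lower bound \cite{Tys00}, $\dim_{\rm ARC}K\ge1+\log M/\log a$, is strict.

\begin{thm}\label{thm:strict}
$\kappa\coloneqq\rho Ma^{1-p}<1$.
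\end{thm}

\begin{rmk}\label{rmk:att}
Suppose that a metric attains $p=\dim_{\rm ARC}K$. Its Newtonian Sobolev space is then $\F$, with comparable energy measures; see \cite{MS25} and \cite[Remark 4.10]{Mur26}. By Theorem \ref{thm:index}, its Cheeger differentiable structure must be one-dimensional, whatever the topological dimension of $K$.
\end{rmk}

\section{Calculus of energy measures}\label{sec:calc}

The tools in this section are of a standard kind. We derive them from (E1)--(E5) in the forms needed later. We use repeatedly that a bounded sequence in $\F$ that converges in $L^p$ converges weakly in $\F$, and that continuous seminorms are weakly lower semicontinuous.

\subsection{Interpolation}

\begin{lem}\label{lem:PI}
Let $f\in\F$. Then $|f_{wi}-f_w|^p\lesssim\E(f\circ F_w)$ for $i\in S$. If $v,w\in W_n$ and $v\sim w$, then
\[
|f_v-f_w|^p\lesssim\sum_{z\in W_n:\ Q_z\supseteq Q_v\cap Q_w}\E(f\circ F_z).
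\]
\end{lem}
\begin{proof}
The first bound follows from (E5). For the second we may assume, by density and (ND), that $f\in\CC$ and that $v,w$ are face-adjacent in the first coordinate direction. Fold $Q$ onto two face-adjacent cubes of level one by successive reflections in the hyperplanes of the level-one grid, and identify these two cubes with $Q_v$ and $Q_w$. The pull-back $g$ of $f$ is continuous on $K$. Up to a symmetry of $Q$, the function $g\circ F_i$ equals $f\circ F_v$ if $i_1=-b$ and $f\circ F_w$ otherwise. Hence $\E(g)\lesssim\E(f\circ F_v)+\E(f\circ F_w)$. Both $f_v$ and $f_w$ are means of $g$ on cells of level one, so the first bound applies.
\end{proof}

We fix a continuous function $\psi\colon K+2\Z^D\to[0,1]$ that equals $1$ on $K$, is supported in $(1+a^{-1})Q$, and belongs to $\CC$ on each translate of $K$. To obtain it, take a $[0,1]$-valued function in $\CC$ that equals $1$ on $\{x_1=-1\}$, vanishes on $\{x_1\ge-1+a^{-1}\}$, and is even in $x_2,\dots,x_D$. Its translates and reflections give a cut-off function for the strip $\{|x_1|\le1\}$. Then take the minimum over the $D$ directions.

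A finite set $\PP$ of words is a \emph{graded partition} if the cylinders $\Sigma_w$, $w\in\PP$, partition $\Sigma$, and $\bigl||v|-|w|\bigr|\le1$ whenever $v,w\in\PP$ and $v\sim w$. For $c\in\R^{\PP}$ put
\[
\varphi_w=\frac{\psi\circ F_w^{-1}}{\sum_{v\in\PP}\psi\circ F_v^{-1}}\in\CC,\qquad I_\PP c=\sum_{w\in\PP}c_w\varphi_w .
\]
If $\supp\varphi_v$ meets $K_w$, then $v\sim w$. Indeed, a cell of level $|v|+1$ that meets $\supp\varphi_v$ must meet $K_v$, and so it is not subdivided in $\PP$. There are only finitely many possibilities for the functions $\varphi_v\circ F_w$. Therefore
\begin{equation}\label{eq:int}
\E\bigl((I_\PP c)\circ F_w\bigr)\lesssim\sum_{v\in\PP,\ v\sim w}|c_v-c_w|^p,\qquad w\in\PP .
\end{equation}
We write $I_n$ for $I_{W_n}$. For $f\in\F$, the interpolations $I_n(f_w)_{w\in W_n}$ converge to $f$ in $L^p$. They are bounded in $\F$ by \eqref{eq:int} and Lemma \ref{lem:PI}, so they converge weakly. With $\E^{(n)}(f)=\rho^n\sum_{v,w\in W_n,\,v\sim w}|f_v-f_w|^p$ this gives
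\begin{equation}\label{eq:disc}
\E(f)\lesssim\liminf_{n}\E^{(n)}(f)\le\sup_n\E^{(n)}(f)\lesssim\E(f).
\end{equation}
For an open set $U\subseteq\R^D$, let $\F_c(U)$ be the set of $f\in\F$ that vanish outside a compact subset of $U$, and put $\CC_c(U)=\CC\cap\F_c(U)$. The same approximation and Mazur's lemma show that $\CC_c(U)$ is dense in $\F_c(U)$.

\subsection{Locality and cut-off}
A \emph{local symmetry} on an open set $O\subseteq\R^D$ is a similarity $\tau$ with $\tau(K\cap O)=K\cap\tau(O)$ that, for some $j\in\Z$ and all large $n$, maps the grid of level $n$ onto the grid of level $n+j$.

\begin{lem}\label{lem:loc}
\begin{enumerate}
\item If $f\in\F$ is constant on an open set $O$, then $\Gamma(f)(O)=0$.
\item If $u\in\CC$, then $\Gamma(u)(\{u=0\})=0$. If $u$ vanishes on the boundary of a relatively open set $O\subseteq K$, then $u\one_O\in\CC$.
\item Let $\tau$ be a local symmetry on $O$. Then $g\mapsto g\circ\tau^{-1}$, extended by zero, maps $\F_c(O)$ onto $\F_c(\tau O)$. If $f,\tilde f\in\F$ and $\tilde f\circ\tau-f$ is constant on $K\cap O$, then $\Gamma(\tilde f)=\rho^j\tau_*\Gamma(f)$ on $\tau O$.
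\end{enumerate}
\end{lem}
\begin{proof}
Part (1) and the last assertion of (3) follow from the definition of $\Gamma$ and (E3), applied on small cells. The first assertion of (3) follows from (E4) for continuous $g$, and then by density.

For (2), put $u_\varepsilon=u-((u\vee-\varepsilon)\wedge\varepsilon)$. Then $u_\varepsilon\to u$ weakly and $u_\varepsilon$ vanishes near $\{u=0\}$, so the first assertion follows by lower semicontinuity. On each sufficiently small cell, $u_\varepsilon\one_O$ equals either $u_\varepsilon$ or $0$. By (E4) it belongs to $\CC$ and has energy at most $\E(u_\varepsilon)$. Now let $\varepsilon\to0$.
\end{proof}

\begin{lem}\label{lem:null}
If $t\in a^{-n}\Z$ for some $n\ge0$, then $\Gamma(f)(\{x_k=t\})=0$ for all $f\in\F$ and all $k$. In particular $\Gamma(f)(K_w)=\rho^{|w|}\E(f\circ F_w)$.
\end{lem}
\begin{proof}
By (E3) and (E4) it suffices to treat $\Pi=\{x_D=t\}$ with $t\in\{-1,0\}$. Let $P_n$ be the set of $w\in W_n$ whose cube meets $\Pi$. For $w\in P_n$, let $c_w$ be the mean of $f$ on the child of $w$ with digit $(b,\dots,b)$. For the other $w\in W_n$, let $c_w=f_w$. Then $I_nc\to f$ weakly. Near $\Pi$, only the functions $\varphi_w$ with $w\in P_n$ are non-zero.

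If $v,w\in P_n$ and $v\sim w$, the chain in (ND) stays in $P_n$. Following the edges of the top faces of its cubes, we join the two chosen children by a bounded chain of face-adjacent children whose digits have last coordinate $b$. By Lemma \ref{lem:PI},
\[
\Gamma(I_nc)(\Pi)\lesssim\rho^n\sum_{v,w\in P_n,\ v\sim w}|c_v-c_w|^p\lesssim\m_f\Bigl(\bigcup_{w\in P_n,\ i_D=b}\Sigma_{wi}\Bigr).
\]
The sets on the right are disjoint for different $n$, so their measures tend to zero. Lower semicontinuity finishes the proof.
\end{proof}

The next lemma replaces multiplication by a cut-off function. It is a cubical version of the Whitney blending of Eriksson-Bique \cite{EB26}.

\begin{lem}\label{lem:cut}
Let $A\subseteq\R^D$ be closed, let $n\ge1$ and let $g\in\F$. There is $\tilde g\in\F$ that equals $g$ on $\{\dist(\cdot,A)<a^{-n}\}$, vanishes on $\{\dist(\cdot,A)>6a^{-n}\}$, and satisfies
\[
\E(\tilde g\circ F_z)\lesssim\sum_{y\in W_n,\ y\sim z}\bigl(\E(g\circ F_y)+|g_y|^p\bigr),\qquad z\in W_n .
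\]
\end{lem}
\begin{proof}
Let $Z$ be the union of the cubes $Q_z$, $z\in W_n$, at distance at most $a^{-n}$ from $A$. Fix $m>n$. Starting from $W_n$, repeatedly replace each word of length less than $m$ whose cube meets $Z$ by its children. The resulting partition $\PP$ is graded, because a cube of level at least $n$ that misses $Z$ is at least its own side length away from $Z$. For $w\in\PP$, put $c_w=g_w$ if the cube of the ancestor of $w$ in $W_n$ meets $Z$, and put $c_w=0$ otherwise.

Let $v\sim w$ in $\PP$, and suppose first that both coefficients are means. Apply Lemma \ref{lem:PI} to subcells of $K_v$ and $K_w$ of level $|w|+1$ with a common point. Since $\PP$ is graded, this gives
\[
\rho^{|w|}|c_v-c_w|^p\lesssim\sum_{y\in\PP,\ y\sim w}\m_g(\Sigma_y).
\]
If only $c_v$ is a mean, then $|w|=n$ and $|v|=n+1$, and $|c_v|^p\lesssim|g_y|^p+\E(g\circ F_y)$ for the parent $y$ of $v$. By \eqref{eq:int}, the function $I_\PP c$ satisfies the required estimate uniformly in $m$. Any weak subsequential limit as $m\to\infty$ has all the stated properties.
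\end{proof}

\subsection{Derivatives of the energy}
Comparable self-similar energies with the same $\rho$ have comparable energy measures, and hence the same index. We use this to replace $\E$ by a smoother energy, through the averaging procedure of \cite{KZ92,Shi24}. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$ and put
\[
\E'(f)=\lim_{n\to\mathcal U}\E^{(n)}(f),\qquad
\E''(f)=\lim_{m\to\mathcal U}\frac1m\sum_{l=0}^{m-1}\rho^l\sum_{w\in W_l}\E'(f\circ F_w).
\]
By \eqref{eq:disc}, $\E''$ is comparable to $\E$, and it satisfies (E1)--(E5) with the same $\rho$. \emph{Until the end of the proof of Theorem \ref{thm:index}, we replace $\E$ by $\E''$.}

Now $\E$ lies in the pointwise closure of the finite sums $\sum_j|L_jf|^p$ with $L_j$ linear. By approximation with cylinders, so does $\|f\|_B^p\coloneqq\Gamma(f)(B)$ for every Borel set $B$. Put
\[
\Gamma(f;g)(B)=\frac1p\frac{d}{dt}\Big|_{t=0}\Gamma(f+tg)(B),\qquad\E(f;g)=\Gamma(f;g)(K),
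\]
and let $\gamma=1\wedge(p-1)$ and $q=2\vee p$. Then
\begin{align}
|\Gamma(f;g)(B)|&\le\|f\|_B^{p-1}\|g\|_B,\label{eq:hol}\\
|\Gamma(f;g)(B)-\Gamma(h;g)(B)|&\lesssim(\|f\|_B+\|h\|_B)^{p-1-\gamma}\|f-h\|_B^\gamma\|g\|_B,\label{eq:cont}\\
\Gamma(f;f-h)(B)-\Gamma(h;f-h)(B)&\gtrsim(\|f\|_B+\|h\|_B)^{p-q}\|f-h\|_B^q.\label{eq:mono}
\end{align}
These are the usual inequalities for $\ell^p$-norms. The second one makes the difference quotients converge uniformly along the approximating sums. So the derivative exists, it is linear in $g$, and all three inequalities pass to the limit. By \eqref{eq:hol}, $\Gamma(f;g)$ is a signed measure.

\section{Harmonic functions and blow-ups}\label{sec:blow}

For an open set $U\subseteq\R^D$ put
\[
\delta(f,U)=\sup\{|\E(f;\varphi)|\mid\varphi\in\F_c(U),\ \E(\varphi)\le1\}\le\Gamma(f)(U)^{1/p'} .
\]
We call $f\in\F$ \emph{harmonic} in $U$ if $\delta(f,U)=0$. We will not need continuity of harmonic functions.

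\begin{lem}\label{lem:cpt}
Suppose that $f_i\to f$ weakly in $\F$ and that $\delta(f_i,U)\to0$. Then $\Gamma(f_i-f)(L)\to0$ for every compact $L\subseteq U$, and $f$ is harmonic in $U$.
\end{lem}
\begin{proof}
Put $g_i=f_i-f$. Choose $d>0$ with $\{\dist(\cdot,L)\le2d\}\subseteq U$, fix $m\in\mathbb N$, and take $n$ with $30a^{-n}<d/m$. For $1\le j\le m$ let $A_j=\{\dist(\cdot,L)\le jd/m\}$. The collars $\{|\dist(\cdot,L)-jd/m|\le12a^{-n}\}$ are disjoint. So for each $i$ some collar, with index $j=j(i)$, has $\Gamma(g_i)$-measure $O(1/m)$.

Apply Lemma \ref{lem:cut} to $g_i$ and $A_j$. The cell means of $g_i$ tend to zero. We obtain $\tilde g_i\in\F_c(U)$ with bounded energies and $\Gamma(\tilde g_i)(K\setminus A_j)\le O(1/m)+o(1)$. Hence
\[
\Gamma(f_i;g_i)(A_j)=\E(f_i;\tilde g_i)-\Gamma(f_i;\tilde g_i)(K\setminus A_j)=O(m^{-1/p})+o(1).
\]
Also $\Gamma(f;g_i)(A_j)\to0$ by weak convergence. The measure $\Gamma(f_i;g_i)-\Gamma(f;g_i)$ is non-negative and $m$ is arbitrary, so its mass on $L$ tends to zero. The two assertions now follow from \eqref{eq:mono} and \eqref{eq:cont}.
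\end{proof}

For $w\in W_n$ put
\[
U_w=F_w\bigl((-2,2)^D\bigr),\qquad\widehat K_w=\bigcup_{v\in W_n,\ v\sim w}K_v .
\]
The \emph{type} of $w$ is the set $F_w^{-1}(\widehat K_w)$. There are finitely many types. If $w$ and $w'$ have the same type, then $\tau=F_{w'}\circ F_w^{-1}$ is a local symmetry on $F_w((-3,3)^D)$. Given $f\in\F$, apply Lemma \ref{lem:cut} to $f-f_w$ and $\overline{U_w}$ at level $n+3$, and move the result by $\tau$. By Lemmas \ref{lem:PI} and \ref{lem:loc} and (E5), we get $\tilde f\in\F$ with
\begin{equation}\label{eq:move}
\tilde f\circ\tau=f-f_w\ \text{ on }K\cap U_w,\qquad\|\tilde f\|_\F^p\le C(w')\,\rho^{-n}\,\Gamma(f)(\widehat K_w).
\end{equation}
Under this transfer, both $\Gamma(f)$ on $U_w$ and $\delta(f,U_w)^{p'}$ are multiplied by $\rho^{|w'|-n}$.

\begin{prop}\label{prop:blow}
Suppose that Theorem \ref{thm:index} fails. Then there are $h_1,h_2\in\F$, a norm $N$ on $\R^2$ and a measure $\nu\ne0$ such that, for every $\xi\in\R^2$, the function $h_\xi=\xi_1h_1+\xi_2h_2$ is harmonic in $(-1,1)^D$ and $\Gamma(h_\xi)=N(\xi)^p\nu$.
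\end{prop}
\begin{proof}
We first show that every $f\in\F$ is asymptotically harmonic, in the spirit of \cite{Che99}:
\begin{equation}\label{eq:ah}
\sum_{w\in W_n}\delta(f,U_w)^{p'}\to0 .
\end{equation}
Choose $\phi_w\in\F_c(U_w)$ with $\E(\phi_w)=\delta(f,U_w)^{p'}\le2\E(f;\phi_w)$, and put $\phi^{(n)}=\sum_{w\in W_n}\phi_w$. The sets $U_w$ have bounded overlap, so $\E(\phi^{(n)})\lesssim\E(f)$. Each $\phi_w$ vanishes on some cell of level $n+1$ in $\widehat K_w$. By Lemma \ref{lem:PI} and (E5),
\[
\|\phi^{(n)}\|_{L^p}^p\lesssim(\rho\,\#S)^{-n}\E(f)\to0 .
\]
Thus $\phi^{(n)}\to0$ weakly and $\E(f;\phi^{(n)})\to0$, which is \eqref{eq:ah}.

Now take $f_1,f_2$ and $\lambda=\Gamma(f_1)+\Gamma(f_2)$ such that $A=\{x\mid N_x\ge c|\cdot|\}$ has positive measure for some $c>0$. Regard $G(x)=N_x^p$ as a bounded measurable map into $C(\mathbb S^1)$, and let $G_w$ be its $\lambda$-mean on $\widehat K_w$. Let $\{\xi^j\}$ be dense in $\mathbb S^1$ and put
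\[
\varepsilon_w=\int_{\widehat K_w}\|G-G_w\|_\infty\,d\lambda+\sum_j2^{-j}\delta(\xi^j_1f_1+\xi^j_2f_2,U_w)^{p'} .
\]
Then $\sum_{w\in W_n}\varepsilon_w\to0$. For the first term this follows by approximating $G$ in $L^1(\lambda)$ by continuous maps, and for the second from \eqref{eq:ah}.

Put $c_1=\lambda(A)/(2\cdot3^D\lambda(K))$. The cells of level $n$ with $\lambda(A\cap K_w)\ge c_1\lambda(\widehat K_w)>0$ carry at least half of $\lambda(A)$. We can therefore choose such words $w^n\in W_n$ with $\varepsilon_{w^n}/\lambda(\widehat K_{w^n})\to0$. Along a subsequence they all have the type of one word $w'$, and $G_{w^n}\to N^p$ for a seminorm $N$. Since $G_{w^n}\ge c_1c^p$, this seminorm is a norm.

Transfer $f_1,f_2$ from $w^n$ to $w'$ by \eqref{eq:move}, and divide them by $(\rho^{|w'|-n}\lambda(\widehat K_{w^n}))^{1/p}$. The resulting functions $g_1^n,g_2^n$ are bounded in $\F$. Put $g^n_\xi=\xi_1g_1^n+\xi_2g_2^n$ and $\lambda_n=\Gamma(g_1^n)+\Gamma(g_2^n)$. Then $\lambda_n(K_{w'})\ge c_1$, and for every $\xi$,
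\[
\delta(g^n_\xi,U_{w'})\to0,\qquad\bigl|\Gamma(g^n_\xi)-N(\xi)^p\lambda_n\bigr|(U_{w'})\to0 .
\]
Here \eqref{eq:cont} is used to pass from the $\xi^j$ to all $\xi$. Let $g_1,g_2$ be weak subsequential limits. By Lemma \ref{lem:cpt}, all their linear combinations are harmonic in $U_{w'}$, and the energy measures converge in total variation on $K_{w'}$. The functions $h_k=g_k\circ F_{w'}$ have the required properties.
\end{proof}

\section{Flux through a mid-plane}\label{sec:flux}

A \emph{mid-plane} is a hyperplane $\Pi=\{x_k=t\}$ with $t\in2a^{-n_0}\Z\cap(-1,1)$ for some $n_0\ge0$. By symmetry we take $k=D$. Since $a$ is odd, $\Pi$ passes through the centers of a layer of cubes at every level $n\ge n_0$. For such $n$ put
\[
P_n=\{w\in W_n\mid F_w(0)\in\Pi\},\qquad\Omega_n=\{|x_D-t|<a^{-n}\},\qquad H=\{x_D>t\}.
\]
Each word of $P_n$ has exactly $M$ children in $P_{n+1}$. The reflection $R$ in $\Pi$ is a local symmetry on $\Omega_{n_0}$.

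\subsection{The flux is a measure}

\begin{prop}\label{prop:kato}
Let $f$ be harmonic in $U$. There is a signed Radon measure $\sigma_f$ on $U$, carried by $K\cap\Pi$, such that
\[
\Gamma(f;\varphi)(H)=\int\varphi\,d\sigma_f\qquad\text{for all }\varphi\in\CC_c(U).
\]
\end{prop}
\begin{proof}
If $\varphi$ vanishes on $\Pi$, then $\varphi\one_H\in\CC_c(U)$ and the left side is zero. So the left side depends only on $\varphi|_\Pi$. Fix a compact set $L\subseteq U$. It suffices to bound $\Gamma(f;\varphi)(H)$ uniformly over $\varphi\in\CC$ with $\supp\varphi\subseteq L$ and $|\varphi|\le1$.

By Lemma \ref{lem:cut} we can alter $f$ away from $\Pi$ so that $f\in\F_c(\Omega_{n_0})$. Let $V\subseteq U\cap\Omega_{n_0}$ be an $R$-invariant open neighborhood of $L\cap\Pi$ on which $f$ is unchanged. Both $f$ and $f\circ R$ are harmonic in $V$. Choose $R$-invariant $\eta_1,\eta_2\in\CC_c(V)$ with values in $[0,1]$, such that $\eta_1=1$ on $K\cap L\cap\Pi$ and $\eta_2=1$ on $\supp\eta_1$. Replace $\varphi$ by $(\varphi\vee-\eta_1)\wedge\eta_1$, and then by the average of this function and its reflection. This does not change $\varphi|_\Pi$. So we may assume that $\varphi\circ R=\varphi$ and $|\varphi|\le\eta_1$.

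Take $f_i\in\CC_c(\Omega_{n_0})$ converging to $f$ in $\F$, and put
\[
u_i=f_i-f_i\circ R,\qquad B_i(g)=\Gamma(f_i;g)-\Gamma(f_i\circ R;g).
\]
The measure $B_i(u_i)$ is non-negative by \eqref{eq:mono}. By symmetry, harmonicity and Lemma \ref{lem:null},
\begin{equation}\label{eq:2flux}
B_i(\varphi)(H)\to\Gamma(f;\varphi)(H)-\Gamma(f;\varphi)(RH)=2\Gamma(f;\varphi)(H).
\end{equation}
Let $\chi\in\CC_c(V)$ with $0\le\chi\le1$, and let $\varepsilon>0$. Since $u_i=0$ on $\Pi$, the functions $\one_H\cdot(\varepsilon^{-1}u_i^+\wedge\chi)$ form a bounded sequence in $\CC_c(V)$. Test the harmonicity of $f$ and $f\circ R$ with them. By \eqref{eq:cont} and Lemma \ref{lem:loc}(2),
\begin{equation}\label{eq:kato}
\varepsilon^{-1}B_i(u_i)\bigl(H\cap\{0<u_i<\varepsilon\chi\}\bigr)+B_i(\chi)\bigl(H\cap\{u_i>0,\ u_i\ge\varepsilon\chi\}\bigr)\to0
\end{equation}
as $i\to\infty$.

Put $Z_{i,\varepsilon}=H\cap\supp\eta_1\cap\{0<u_i<\varepsilon\}$. The choice $\chi=\eta_2$ in \eqref{eq:kato} gives $\limsup_iB_i(u_i)(Z_{i,\varepsilon})=O(\varepsilon)$. By \eqref{eq:mono} and \eqref{eq:cont}, for each fixed $g\in\F$,
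\[
\lim_{\varepsilon\to0}\limsup_{i\to\infty}|B_i(g)|(Z_{i,\varepsilon})=0 .
\]
Now use \eqref{eq:kato} with $\chi=(\eta_1\pm\varphi)/2$, drop its first term, and let $\varepsilon\to0$. We obtain $\limsup_iB_i(\eta_1\pm\varphi)(H\cap\{u_i>0\})\le0$. Therefore
\[
\limsup_{i}\bigl|B_i(\varphi)(H\cap\{u_i>0\})\bigr|\le2\E(f)^{1/p'}\E(\eta_1)^{1/p}.
\]
The same argument for $-f$ treats $H\cap\{u_i<0\}$. On $\{u_i=0\}$ the measure $B_i(\varphi)$ vanishes, by Lemma \ref{lem:loc}(2) and \eqref{eq:cont}. With \eqref{eq:2flux}, this gives a bound independent of $\varphi$.
\end{proof}

\subsection{Decay of energy when the flux is small}

\begin{prop}\label{prop:fold}
There is a constant $C_0$, depending only on $K$ and $\E$, with the following property. If $w\in P_n$, $f$ is harmonic in $U_w$, and $\sigma_f=0$ on $U_w$, then
\[
\Gamma(f)(K_w\cap\Omega_{n+k})\le C_0a^{-k}\,\Gamma(f)(U_w)\qquad\text{for all }k\ge0 .
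\]
\end{prop}
\begin{proof}
Write $F_w(0)=(y,t)$. Put $B_r=\{x\mid|x'-y|<r\}$ and $e_j(r)=\Gamma(f)(B_r\cap\Omega_j)$. We claim that, for $j>n$ and $a^{-n}\le r\le\frac32a^{-n}$,
\begin{equation}\label{eq:step}
e_{j+1}(r)\le a^{-1}e_j(r)+C\Delta,\qquad\Delta\coloneqq e_j(r+4a^{-j})-e_j(r-4a^{-j}).
\end{equation}

Divide $H\cap\Omega_j$ into the layers
\[
H_l=\{(l-1)a^{-j-1}<x_D-t<la^{-j-1}\},\qquad1\le l\le a .
\]
Each $K\cap H_l$ consists of halves of cells of level $j+1$, and the boundaries of the layers carry no energy. Let $\Theta_l\colon\overline H\to\overline H$ be the continuous map that is the identity on and above $H_l$, and folds each of $H_1,\dots,H_{l-1}$ onto $H_l$ by successive reflections in the hyperplanes between the layers. By monotonicity, $\Theta_l$ sends each half-cell of $K$ in these layers onto a half-cell of $K$ with the same parent.

For $f\in\CC$, define $g_l=f\circ\Theta_l-f$ on $K\cap\overline H$. Extend it evenly to $K\cap\Omega_j$, and by zero to the rest of $K$. On each cell of level $j+1$ in $\overline{\Omega_j}$, it is a difference of two functions. Each is a copy of $f$ on a cell with the same parent, or the even extension of one half of such a copy. Even extensions belong to $\CC$ by Lemma \ref{lem:loc}(2), so $g_l\in\CC$. The map $f\mapsto g_l$ is linear and kills constants. With (E5) we get
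\begin{equation}\label{eq:gl}
\E(g_l\circ F_z)+\|g_l\circ F_z\|_{L^p}^p\lesssim\E(f\circ F_z),\qquad z\in P_j .
\end{equation}
Put $A_m=\Gamma(f)(B_r\cap H_m)$. Since $\Theta_l$ is injective on each layer and preserves $x'$,
\begin{equation}\label{eq:copy}
\Gamma(f+g_l)(B_r\cap H_m)\le A_l,\qquad m<l .
\end{equation}
By density, $g_l$ is defined for every $f\in\F$, and \eqref{eq:gl} and \eqref{eq:copy} remain valid.

Apply Lemma \ref{lem:cut} to $g_l$ and $\overline{B_r\cap\Omega_j}$ at level $j+2$. We get $\tilde g_l\in\F_c(U_w)$. As $g_l$ vanishes where $|x_D-t|\ge(a-1)a^{-j-1}$, the measure $\Gamma(\tilde g_l)$ is carried by $\Omega_j\cap B_{r+a^{-j}}$. By \eqref{eq:gl}, its mass outside $B_r$ is at most $C\Delta$. The flux vanishes, so $\Gamma(f;\tilde g_l)(H)=0$, and convexity gives $\Gamma(f)(H)\le\Gamma(f+\tilde g_l)(H)$. Cancelling the common parts and using \eqref{eq:copy}, we find
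\[
A_1+\dots+A_{l-1}\le(l-1)A_l+C\Delta,\qquad2\le l\le a .
\]
So the averages $(A_1+\dots+A_l)/l$ are non-decreasing in $l$ up to errors $C\Delta$, and hence $A_1\le(A_1+\dots+A_a)/a+C\Delta$. The same argument applies below $\Pi$, since by harmonicity $\Gamma(f;\varphi)(RH)=0$ as well. Adding the two inequalities proves \eqref{eq:step}.

To iterate, fix $k_0\ge1$ such that $2^{-i-2}\ge16a^{-i}$ for all $i\ge k_0$, and put $r_{n+k_0}=\frac32a^{-n}$. Given $r_j$, the interval $[r_j-2^{n-j-2}a^{-n},r_j]$ contains at least $c(a/2)^{j-n}$ non-overlapping intervals of length $8a^{-j}$. Let $r_{j+1}$ be the center of one on which the increment of $e_j$ is smallest. Then all the $r_j$ exceed $a^{-n}$, and \eqref{eq:step} gives
\[
e_{j+1}(r_{j+1})\le a^{-1}\bigl(1+C(2/a)^{j-n}\bigr)e_j(r_j).
\]
The product of the factors in parentheses converges, because $a\ge3$. This proves the proposition.
\end{proof}

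\begin{cor}\label{cor:decay}
For each $k\ge0$ there is $C_k'$ such that, whenever $\Pi$ is a mid-plane, $w\in P_n$, and $f$ is harmonic in $U_w$,
\[
\Gamma(f)(K_w\cap\Omega_{n+k})\le2C_0a^{-k}\,\Gamma(f)(\widehat K_w)+C_k'\bigl(\rho^{-n/p}|\sigma_f|(U_w)\bigr)^{p'}.
\]
\end{cor}
\begin{proof}
Suppose that the inequality fails with $C_k'=i$ for every $i\in\mathbb N$. We may assume that the words involved have the type of a single word $w'$, of length $n'$. Transfer the functions to $w'$ by \eqref{eq:move}. This multiplies energy and flux by $\rho^{n'-n}$, so the left side and the last term are multiplied by the same factor $\rho^{n'-n}$. Normalize so that $\rho^{n'-n}\Gamma(f)(\widehat K_w)=1$.

We obtain a bounded sequence $f_i\in\F$, harmonic in $U_{w'}$, such that
\[
\Gamma(f_i)(U_{w'})\le1,\qquad\Gamma(f_i)(K_{w'}\cap\Omega_{n'+k})>2C_0a^{-k},\qquad|\sigma_{f_i}|(U_{w'})\to0 .
\]
Here the slab and the flux refer to the mid-plane of $Q_{w'}$. By Lemma \ref{lem:cpt} and \eqref{eq:cont}, a weak subsequential limit $f$ is harmonic in $U_{w'}$ and has zero flux there. It satisfies $\Gamma(f)(U_{w'})\le1$ and $\Gamma(f)(K_{w'}\cap\Omega_{n'+k})\ge2C_0a^{-k}$. This contradicts Proposition \ref{prop:fold}.
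\end{proof}

\section{Proof of Theorem \ref{thm:strict}}\label{sec:strict}

Suppose that $\kappa\ge1$. By monotonicity $S_0=T\times J$ is contained in $S$, and it generates a bundle of vertical segments in $K$. We will show that every $f\in\CC$ has zero mean increment along this bundle.

For $f\in\CC$ define its means on the two ends of the bundle by
\[
t^\pm(f)=\lim_{j\to\infty}M^{-j}\sum_{v\in(T\times\{\pm b\})^j}f_v,\qquad\Lambda(f)=t^+(f)-t^-(f).
\]
By Lemma \ref{lem:PI} and H\"older's inequality, consecutive terms of this sequence differ by at most $C((M\rho)^{-j}\E(f))^{1/p}$. Since $M\rho\ge a^{p-1}>1$,
\begin{equation}\label{eq:trace}
\Bigl|t^\pm(f)-\int f\,d\mu\Bigr|\lesssim\E(f)^{1/p}.
\end{equation}
By continuity, $t^+(f\circ F_v)=t^-(f\circ F_{v'})$ when $Q_{v'}$ lies directly above $Q_v$. Hence $\Lambda(f)=M^{-1}\sum_{i\in S_0}\Lambda(f\circ F_i)$.

Fix $f\in\CC$. For $v\in W_n$ put $d(v)=a^n\Lambda(f\circ F_v)$ and $\theta(v)=a^n\E(f\circ F_v)^{1/p}$. Then
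\begin{equation}\label{eq:theta}
|d(v)|^p\lesssim\theta(v)^p=\kappa^{-n}(Ma)^n\m_f(\Sigma_v)\le(Ma)^n\m_f(\Sigma_v).
\end{equation}
Let $\mathbb P$ be the uniform Bernoulli measure on $S_0^{\mathbb N}$, so that cylinders of length $n$ have mass $(Ma)^{-n}$. Under $\mathbb P$, the sequence $d(\omega_1\cdots\omega_n)$ is a martingale, and it is bounded in $L^p$ by \eqref{eq:theta}. Let $d_\infty$ be its limit. Let $G$ be the density of the absolutely continuous part of $\m_f$ with respect to $\mathbb P$.

We apply Lebesgue's differentiation theorem for cylinders to $d_\infty$, to $G$, and to the singular part of $\m_f$. For $\mathbb P$-a.e.\ $\omega$ and every fixed word $v$, with $w=\omega_1\cdots\omega_n$ and $n\to\infty$, it gives
\begin{equation}\label{eq:leb}
\begin{aligned}
&d(wv)\to d_\infty(\omega),\quad\limsup\theta(wv)^p\le G(\omega)&&\text{if all letters of $v$ are in $S_0$},\\
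&\theta(wv)\to0&&\text{otherwise.}
\end{aligned}
\end{equation}

We have $S\ne S_0$. Otherwise, by symmetry, $S$ would be invariant under changing any one coordinate, and would equal $J^D$. So there are face-adjacent digits $i\in S_0$ and $j\in S\setminus S_0$. Their common face is vertical. Fix a vertical edge of this face and an integer $l\ge1$. Let $v_1,\dots,v_{a^l}\in S_0^{l+1}$ be the words whose cubes lie in $Q_i$ along this edge, listed from bottom to top.

For $g\in\CC$, the sum $\sum_m\Lambda(g\circ F_{v_m})$ equals $t^+(g\circ F_{v_{a^l}})-t^-(g\circ F_{v_1})$. Each of the two end cells is face-adjacent to a subcell of $K_j$. Comparing means through $K_j$, by \eqref{eq:trace} and Lemma \ref{lem:PI}, we get
\[
\Bigl|\sum_{m}\Lambda(g\circ F_{v_m})\Bigr|\le C\E(g\circ F_{v_1})^{1/p}+C\E(g\circ F_{v_{a^l}})^{1/p}+C(l)\,\E(g\circ F_j)^{1/p},
\]
where $C$ does not depend on $l$. Take $g=f\circ F_w$ and multiply by $a^{n+1}$:
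\[
a^{-l}\Bigl|\sum_md(wv_m)\Bigr|\le Ca^{-l}\bigl(\theta(wv_1)+\theta(wv_{a^l})\bigr)+C(l)\,\theta(wj).
\]
By \eqref{eq:leb}, $|d_\infty|\le2Ca^{-l}G^{1/p}$ almost surely. As $l$ is arbitrary, $d_\infty=0$, and so $\Lambda(f)=\int d_\infty\,d\mathbb P=0$. This is impossible for all $f\in\CC$, since $\CC$ is dense in $C(K)$.\qed

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:index}}
Suppose that the theorem fails, and take $h_\xi$, $N$ and $\nu$ from Proposition \ref{prop:blow}. Let $\Xi=\{\xi\mid N(\xi)=1\}$, so that $\Gamma(h_\xi)=\nu$ for all $\xi\in\Xi$. Put
\[
s(w)=\rho^{|w|/p}\nu(K_w)^{1/p'}.
\]
By \eqref{eq:hol}, $|\Gamma(h_\xi;g)|(K_w)\lesssim s(w)\,\E(g\circ F_w)^{1/p}$ for $\xi\in\Xi$ and $g\in\F$. Fix a mid-plane $\Pi$, write $\sigma_\xi$ for the flux of $h_\xi$ through it, and put
\[
\lambda_n=\sum_{w\in P_n}s(w)\,\delta_{F_w(0)} .
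\]
In Steps 1--3 we prove that
\begin{equation}\label{eq:goal}
\lambda_n(rQ)\to0\qquad\text{for every }r\in(0,1).
\end{equation}

\smallskip
\noindent\emph{Step 1: a recursive inequality.}
Let $w\in P_n$, where $n>n_0$ and $U_w\subseteq(-1,1)^D$. It has $M^k$ descendants in $P_{n+k}$. By H\"older's inequality and Corollary \ref{cor:decay}, for every $\xi\in\Xi$,
\begin{align*}
\sum_{v\in P_{n+k},\ K_v\subseteq K_w}s(v)&\le\rho^{(n+k)/p}M^{k/p}\,\nu(K_w\cap\Omega_{n+k})^{1/p'}\\
&\le C\kappa^{k/p}\sum_{z\in W_n,\ z\sim w}s(z)+C(k)\,|\sigma_\xi|(U_w),
\end{align*}
where $C$ does not depend on $k$. The parent $\hat z$ of each such $z$ lies in $P_{n-1}$, and $s(z)\le\rho^{1/p}s(\hat z)$. We are free to choose $\xi$ separately for each $w$.

Fix $r<r'<1$ and put
\[
X_n=\lambda_n\bigl((r+3a^{-n})Q\bigr),\qquad Y_n=\sum_{w\in P_n,\ U_w\subseteq r'Q}\ \inf_{\xi\in\Xi}|\sigma_\xi|(U_w).
\]
Sum the preceding inequality over $w$. By Theorem \ref{thm:strict} we can fix $k$ so large that, for all large $n$,
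\begin{equation}\label{eq:rec}
X_{n+k}\le\tfrac12X_{n-1}+C(k)\,Y_n .
\end{equation}
By Proposition \ref{prop:kato} and bounded overlap, $Y_n$ is bounded. Hence so is $X_n$. As $r$ is arbitrary, a subsequence of $\lambda_n$ converges vaguely on $(-1,1)^D$ to a Radon measure $\lambda_\infty$.

\smallskip
\noindent\emph{Step 2: continuity of the flux in $\xi$.}
We claim that
\begin{equation}\label{eq:dom}
|\sigma_\xi-\sigma_{\xi'}|\le C\,N(\xi-\xi')^\gamma\,\lambda_\infty,\qquad\xi,\xi'\in\Xi .
\end{equation}
Let $\phi$ be continuous with compact support in $(-1,1)^D$. Put $c_w=\phi(F_w(0))$ for $w\in P_{n+1}$, and $c_w=0$ for the other words of $W_{n+1}$. Then $\phi_n=I_{n+1}c$ converges to $\phi$ uniformly on $K\cap\Pi$. It is supported in the cells of $P_n$ near $\supp\phi$. Apply \eqref{eq:cont} and \eqref{eq:int} on each of these cells, and recall that $\Gamma(h_\xi-h_{\xi'})=N(\xi-\xi')^p\nu$. We get
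\[
\Bigl|\int\phi_n\,d(\sigma_\xi-\sigma_{\xi'})\Bigr|\le C\,N(\xi-\xi')^\gamma\Bigl(\int|\phi|\,d\lambda_n+o(1)\Bigr).
\]
Passing to the limit along the subsequence proves \eqref{eq:dom}.

\smallskip
\noindent\emph{Step 3: $Y_n\to0$.}
We have $\sigma_{-\xi}=-\sigma_\xi$, so \eqref{eq:dom} shows that $\sigma_\xi$ is absolutely continuous with respect to $\lambda_\infty$. Given $\varepsilon>0$, choose $\xi^0,\dots,\xi^m\in\Xi$ with $\xi^m=-\xi^0$ and $N(\xi^l-\xi^{l+1})\le\varepsilon$. Let $g_l$ be the density of $\sigma_{\xi^l}$. Then $g_m=-g_0$ and $|g_l-g_{l+1}|\le C\varepsilon^\gamma$. The sequence $g_0,\dots,g_m$ changes sign or vanishes, so
\[
\min_l|g_l|\le C\varepsilon^\gamma\qquad\lambda_\infty\text{-a.e.}
\]
The sets $U_w$, $w\in P_n$, have bounded overlap and their diameters tend to zero. Therefore
\[
\limsup_nY_n\le\limsup_n\sum_{\substack{w\in P_n\\U_w\subseteq r'Q}}\min_l\int_{U_w}|g_l|\,d\lambda_\infty\le C\int_{r'Q}\min_l|g_l|\,d\lambda_\infty .
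\]
The last inequality is clear for continuous $g_l$, and follows in general by approximation in $L^1(r'Q,\lambda_\infty)$. Since $\varepsilon$ is arbitrary, $Y_n\to0$. Now \eqref{eq:rec} gives $X_n\to0$, which proves \eqref{eq:goal}.

\smallskip
\noindent\emph{Step 4: conclusion.}
Let $B=(-t,t)^D$ with $t\in2a^{-n_0}\Z\cap(0,1)$ for some $n_0$, so that the faces of $B$ lie in mid-planes. Let $\eta_n=I_nc$, where $c_w=1$ if $Q_w\subseteq\overline B$ and $c_w=0$ otherwise. Let $\mathcal Z_n$ be the set of $z\in W_n$ with $\dist(Q_z,\partial B)\le a^{-n}$, and let $Z_n$ be the union of their cells. Then $\eta_n=\one_B$ on $K\setminus Z_n$, and $\E(\eta_n\circ F_z)\lesssim1$. For large $n$, the parent of each $z\in\mathcal Z_n$ is centered on one of the $2D$ mid-planes that bound $B$. So \eqref{eq:goal} gives $\sum_{z\in\mathcal Z_n}s(z)\to0$.

Fix $\xi\in\Xi$ and $\varphi\in\CC$ with $0\le\varphi\le1$. For large $n$ we have $\E(h_\xi;\varphi\wedge\eta_n)=0$. By Lemma \ref{lem:loc}(2),
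\[
|\Gamma(h_\xi;\varphi)(B\setminus Z_n)|\le|\Gamma(h_\xi;\varphi)|(Z_n)+|\Gamma(h_\xi;\eta_n)|(Z_n).
\]
The first term on the right tends to zero by Lemma \ref{lem:null}. The second is at most $C\sum_{z\in\mathcal Z_n}s(z)$, and so it tends to zero too. Thus $\Gamma(h_\xi;\varphi)(B)=0$. By linearity and density this holds for every $\varphi\in\F$. The choice $\varphi=h_\xi$ gives $\nu(B)=0$. Letting $t\to1$ and using Lemma \ref{lem:null}, we get $\nu=0$, a contradiction.\qed

\subsection{Proof of Theorem \ref{thm:grad}}
We return to the energy originally given, which also has index one. Take a sequence $\{f_j\}\subseteq\CC$ that is dense in $\F$, and put
\[
\nu=\sum_j2^{-j}(1+\E(f_j))^{-1}\Gamma(f_j).
\]
By density, every energy measure is absolutely continuous with respect to $\nu$. For $\nu$-a.e.\ $x$, the densities define a non-zero seminorm $N_x$ on the span $\mathcal D$ of the $f_j$. Let $j(x)$ be the least index with $N_x(f_{j(x)})>0$. By Theorem \ref{thm:index}, each $f_j$ is a multiple of $f_{j(x)}$ modulo the kernel of $N_x$. So for $f\in\mathcal D$ there is a unique $c\in\R$ with $N_x(f-cf_{j(x)})=0$. Define $\partial f(x)=c\,N_x(f_{j(x)})$. This is measurable in $x$ and linear in $f$, and $|\partial f(x)|=N_x(f)$. Extending $\partial$ to $\F$ by continuity proves (1).

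For (2), let $\varepsilon>0$ and take $n$ so large that $\Phi'$ oscillates by at most $\varepsilon$ on each interval $f(K_w)$, $w\in W_n$. Let $c_w$ be one of its values there. By (E2),
\[
\int_{K_w}|\partial(\Phi\circ f)-c_w\,\partial f|^p\,d\nu\lesssim\varepsilon^p\,\Gamma(f)(K_w).
\]
Summing over $w$ and letting $\varepsilon\to0$ gives the chain rule. The product rule follows by polarization.

For (3), put $u=\partial f/\partial g$ on $\{\partial g\ne0\}$. For $c\in\R$,
\[
\Gamma(f-cg)(K_w)=\int_{K_w}|u-c|^p\,d\Gamma(g)+\Gamma(f)\bigl(K_w\cap\{\partial g=0\}\bigr).
\]
Here $u\in L^p(\Gamma(g))$, and the measure in the last term is singular with respect to $\Gamma(g)$. Take $w=[x]_n$ and $c=u(x)$. By Lebesgue's differentiation theorem along cells, both terms are $o(\Gamma(g)(K_w))$ for $\Gamma(g)$-a.e.\ $x$.\qed

\subsection{Proof of Theorem \ref{thm:qs}}
In this proof the constants may depend on $\Psi$. Let $f\in\CC$. For $w\in W_n$ choose $x_w\in K_w$ and put $d_w=\diam\Psi(K_w)$. Let $c_w$ be the mean of $f$ on a cell that contains $\Psi(x_w)$ and has diameter comparable to $d_w$. Then $I_nc\to f\circ\Psi$ uniformly.

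If $v\sim w$, then $d_v$ and $d_w$ are comparable. The connected set $\Psi(K_v\cup K_w)$ meets a bounded number of cells of that size. Since $\rho=1$, Lemma \ref{lem:PI} and quasisymmetry give
\[
|c_v-c_w|^p\lesssim\Gamma(f)\bigl(B(\Psi(x_w),Cd_w)\bigr)\le\Gamma(f)\bigl(\Psi(K\cap B(x_w,C'a^{-n}))\bigr).
\]
The balls $B(x_w,C'a^{-n})$ have bounded overlap. By \eqref{eq:int}, the sequence $I_nc$ is bounded in $\F$, so $f\circ\Psi\in\CC$. Lower semicontinuity gives $\Gamma(f\circ\Psi)(L)\lesssim\Gamma(f)(\Psi(L))$ for closed sets $L$. Applying the same to $\Psi^{-1}$, we see that $\Psi_*\Gamma(f\circ\Psi)$ and $\Gamma(f)$ are comparable, uniformly in $f$.

For $\nu$-a.e.\ $x$, the $p$th roots of the densities of $\Psi_*\Gamma(f\circ\Psi)$ therefore define a seminorm on $\mathcal D$ that is comparable to $|\partial f(x)|$. Two seminorms with the same kernel of codimension one are proportional. Let $\omega_\Psi(x)$ be the $p$th power of their ratio. This proves the formula on $\mathcal D$, and it extends to $\CC$ by continuity.\qed

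\end{document}
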